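\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[equation]{}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\hGamma}{\widehat{\Gamma}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
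\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Dv}{\operatorname{Div}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\iu}{\mathtt{i}}

\begin{document}

\title{Gamma conjectures for Fano manifolds\\ via jets of the anticanonical cone}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every Fano manifold, the flat section of the quantum connection
given by the Gamma class decays at least as fast as $e^{-T/z}$, up to a power of $z$,
where $T$ is the A-model conifold value. This is the decay predicted by the strong form of
the modified Gamma conjecture I. We deduce the mirror symmetric Gamma
conjecture for every positive Laurent polynomial mirror, provided that $T$ is a simple
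eigenvalue of $c_1\star$ and is the largest real one.
The proof extends Euler's limit formula for $\Gamma(\lambda)$ to the anticanonical cone.
\end{abstract}

\section{Overview}

This paper is about two expectations for an $n$-dimensional Fano manifold $F$
and its Gamma class $\hGamma_F$.
\begin{itemize}
\item[(1)] The flat section attached to $\hGamma_F$ decays at the rate at which
the quantum period grows \cite{GGI,GHIKLS}.
\item[(2)] Its central charge is the integral of $e^{-W/z}$ over the positive real locus
of a mirror $W$ \cite{Iri23}.
\end{itemize}
They have been verified for various classes of examples, by means of an explicit mirror
or an explicit $J$-function. The argument given here uses neither.

\begin{para}
Let $\JJ_0$ be the identity of $H^*(F)$, and for $d\ge 1$ put
$\JJ_d(z)\beta=\sum_i\langle\beta,\phi^i/(z-\psi)\rangle_{0,2,d}\,\phi_i$.
Here $\{\phi_i\}$, $\{\phi^i\}$ are dual bases and we sum over all curve classes
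of anticanonical degree $d$. Define
\[
Z_\beta(t)=\sum_{d\ge0}\int_F\hGamma_F\,t^{d-c_1}\,\JJ_d(-1)\beta .
\]
Let $\mu=(\deg-n)/2$ and let $L(z)$ be the adjoint of $\sum_d\JJ_d(-z)$.
The sections $\mathfrak{s}_\alpha(z)=L(z)z^{-\mu}z^{c_1}\alpha$ are flat for the quantum
connection $z\partial_z-z^{-1}(c_1\star)+\mu$, and the $Z_\beta$ are the components
of $\mathfrak{s}=\mathfrak{s}_{\hGamma_F}$:
\[
(\mathfrak{s}(z),\beta)=z^{(\deg\beta-n)/2}Z_\beta(1/z).
\]
The quantum period is $G(t)=\sum_dG_dt^d$, where $G_d$ is the $H^0$-component of
$\JJ_d(1)1$. The \emph{A-model conifold value} \cite{GHIKLS} is
$T=\limsup_d|d!\,G_d|^{1/d}$.
\end{para}

\begin{theorem}\label{thm:decay}
Let $F$ be any Fano manifold. For every $\beta\in H^*(F)$, the function $Z_\beta(t)$
is a linear combination of functions
\[
t^j\int_{[T,\infty)}e^{-ut}\,d\nu(u)\qquad(\Re t>0)
\]
with $0\le j\le n$ and $\nu$ a positive measure. In particular
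$e^{T/z}\mathfrak{s}(z)$ has moderate growth as $z\to0$ in every sector
$|\arg z|\le\pi/2-\epsilon$.
\end{theorem}

The original Gamma conjecture I is false. Galkin, Hu, Iritani, Ke, Li and Su \cite{GHIKLS}
replaced it by a weak form, which assumes that $T$ is a simple rightmost eigenvalue of
$c_1\star$, and a strong form, which drops that assumption.
Theorem \ref{thm:decay} assumes nothing about the spectrum.

By a \emph{positive mirror} of $F$ we mean a Laurent polynomial $W(y_1,\dots,y_n)$ with
non-negative coefficients such that the constant term of $e^{tW}$ is $G(t)$, the origin is
interior to the Newton polytope, and the exponents of $W$ generate $\Z^n$.
The last condition only normalizes the volume form.

\begin{theorem}\label{thm:mirror}
Suppose that $T$ is a simple eigenvalue of $c_1\star$ on $H^{\rm even}(F)$ and that no
real eigenvalue exceeds $T$. Then every positive mirror $W$ of $F$ satisfies the
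mirror symmetric Gamma conjecture
\[
\int_{(\R_{>0})^n}e^{-W/z}\frac{dy_1\cdots dy_n}{y_1\cdots y_n}
=\int_F\bigl(z^{c_1}z^{\deg/2}J_F(0,-z)\bigr)\cup\hGamma_F \qquad (z>0).
\]
\end{theorem}

The right-hand side is $Z_1(1/z)$. Iritani \cite[\S4]{Iri23} showed that this equality implies the
corresponding ones for $K_F$ and for anticanonical sections. Hence we get:

\begin{corollary}
In the situation of Theorem \ref{thm:mirror}, the Gamma conjectures of \cite[\S4]{Iri23}
hold at $\tau=0$ for $K_F$ and for every smooth $Y\in|{-K_F}|$. The latter says that,
for $u\gg0$ and with $I_Y$ the $I$-function of $Y$,
\[
u\int_{(\R_{>0})^n\cap W^{-1}(u)}\frac{d\log y_1\cdots d\log y_n}{dW}
=\int_YI_Y(-c_1\log u,-1)\cup\hGamma_Y .
\]
\end{corollary}

\begin{remark}
Theorem \ref{thm:mirror} falls short of the full conjecture of \cite{Iri23} in two ways.
We treat only $\tau=0$, and we have not removed the spectral hypothesis.
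Theorem \ref{thm:decay} shows that $\mathfrak{s}$ involves only real eigenvalues
$u\ge T$, but does not show that the conifold point alone contributes.
\end{remark}

\begin{remark}
The mirror symmetric Gamma conjecture was proved for toric varieties and toric complete
intersections in \cite{Iri09,Iri11}, for del Pezzo surfaces in \cite{FWZ} and for flag
varieties in \cite{Chow}; see also \cite{You}. For Gamma conjecture I see
\cite{GGI,GZ,GI,GHIKLS}. The idea of reading quantum cohomology from a circle action on a
loop space is Givental's \cite{Giv95}, and the resulting heuristic explanation of
$\hGamma_F$ is discussed in \cite{GGI}. Our proof may be viewed as a finite-dimensional
form of that heuristic. Equivariant multiplicities of jet schemes were studied
in \cite{AS}. The use of Newton's method near the vertex follows the ideas of
Grinberg--Kazhdan and Drinfeld \cite{GK,Dr}.
\end{remark}

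\begin{para}
In Euler's formula $\Gamma(\lambda)=\lim N!\,N^\lambda/\lambda(\lambda+1)\cdots(\lambda+N)$,
the factor $1/\lambda\cdots(\lambda+N)$ is the equivariant multiplicity of the space of
$N$-jets in $\C$. We replace $\C$ by the anticanonical cone. The multiplicities are
positive, and their poles at $\lambda=0$ produce $\hGamma_F$.
In \S\S\ref{sec:jets}--\ref{sec:limit} we show that the limit obeys a recursion
indexed by the jets through the vertex. In \S\ref{sec:GW} we show that Gromov--Witten theory obeys
the same recursion up to a scalar term. The theorems are proved in
\S\S\ref{sec:pos}--\ref{sec:mirror}. For $\PP^1$ one has $Z_1=2K_0(2t)$, $T=2$ and
Theorem \ref{thm:decay} is classical, so we assume $n\ge2$ in its proof.
\end{para}

\section{Jets of the anticanonical cone}\label{sec:jets}

\begin{para}
Let $R=\bigoplus_kH^0(F,-kK_F)$ and $\hF=\Spec R$. The complement $\hF^\circ\subset K_F$
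of the vertex is a $\C^\times$-bundle over $F$. It carries a nowhere vanishing
$(n+1)$-form $\Omega$ of degree one. Choose generators $x_i$ of $R$ of degrees $a_i$ and
write $\alpha\cdot x=(\alpha^{a_i}x_i)$. Choose finitely many homogeneous vector fields
$\xi$ on $\hF$ of non-negative degree which generate $T\hF^\circ$. Let $c$ be an integer bounding the
$a_i$, the degrees of the $\xi$ and the degrees of a set of equations for $\hF$.

Let $\cJ_N$ be the scheme of jets $x_i(s)=\sum_{l\le N}x_{il}s^l$ in $\hF$.
Let $X_N$ be the closure of the open part $\cJ_N^\circ=\{x(0)\ne0\}$.
Let $\cJ_N^{\ge d}$ be the locus of jets $x=s^d\cdot x'$. Taking the \emph{residual} $x'$
gives a map $\rho_d\colon\cJ_N^{\ge d}\to\cJ_{N-cd}$. The $O(d)$ coordinates forgotten
by $\rho_d$ are called \emph{top coordinates}. We say that $x$ has \emph{depth} $d$ if
$x'(0)\neq0$. For $N\ge c$, a jet with $x(0)=0$ lies in $\cJ_N^{\ge1}$. Otherwise its
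coefficients with the least $l/a_i$ would give a point of $\hF^\circ$ with non-trivial stabilizer.
\end{para}

\begin{para}\label{para:mult}
We fix a smooth projective variety $S$ with a very ample class $h$; it will be a point or $F$.
Give $x_{il}$ the weight $a_i\lambda+lz$ for the torus which scales $\hF$ and $s$, and set $z=1$.
For an invariant subvariety $B$ of $S\times\Spec\C[x_{il}]$, the \emph{equivariant multiplicity}
\cite{Brion} is
\[
m(B;\lambda)=[B]\Big/\prod(a_i\lambda+l)\in H^*(S)(\lambda).
\]
It is preserved by equivariant degenerations. Scaling one coordinate to zero
degenerates $B$ to a sum of varieties $B'\times\{0\}$ and $B''\times\A^1$. One of the $B'$, $B''$ is
the closure of the projection of $B$. Doing this for all coordinates we get
\[
m(B;\lambda)=\sum_\nu[S_\nu]\prod_{(i,l)\in I_\nu}(a_i\lambda+l)^{-1}
\]
with subvarieties $S_\nu\subset S$. For $\lambda>0$ let $|B|_\lambda$ be this sum with
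$[S_\nu]$ replaced by its degree. Replacing in addition $a_i\lambda+l$ by $a_i$
gives the weighted degree $\deg B$, which is defined as soon as $B$ is invariant under scaling $\hF$.
We have $\|m(B;\lambda)\|\le C|B|_{\Re\lambda}$. We write $m_N(\lambda)=m(X_N;\lambda)$.

Let $f$ be a section of $\cO_S(bh)$ which is a polynomial of weight $a\lambda+l$ in the
jet coordinates. If $f|_B\neq0$ then
\begin{equation}\label{eq:bezout}
m(\dv_Bf;\lambda)=(a\lambda+l+bh)\,m(B;\lambda).
\end{equation}
Iteration gives \emph{B\'ezout's inequality}. If $B$ is intersected with the zeros of sections
having $a\lambda+l+b\le w$, then the components $B'$ of codimension $q$ satisfy
$\sum|B'|_\lambda\le w^q|B|_\lambda$. The same holds for $\deg$, with $a+b\le w$.
\end{para}

\begin{para}\label{para:cyl}
Let $F_k$ be the space of $k$-jets in $F$. A \emph{cylinder of order $k$} is an irreducible closed
subvariety $A\subset S\times F_k$ invariant under scaling $s$. We identify it with its preimages in
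higher jet spaces and write $j(A)$ for its codimension. For $N\ge k$ let
$A_N\subset S\times\cJ_N$ be the closure of its preimage in $S\times\cJ_N^\circ$.
The whole space is the cylinder $\one$. A set of cylinders is \emph{bounded} if they have a common order $k$
and $\deg A_k$ is bounded.

Let $E$ be the Euler field of $\hF$. An invariant subvariety $B\subset S\times\cJ_N$ has
\emph{order $k$} if the vector fields $s^lE$ $(l\ge0)$ and $s^l\xi$ $(l>k)$ are tangent to it.
If such a $B$ meets the open part, then $B=A_N$ for a cylinder of order $k$.
Derivations preserve minimal primes, so the components of $B\cap\cJ_N^{\ge d}$ have order $k$ as well.
On residuals $s^l\xi$ acts as $s^{l+d\deg\xi}\xi$. Hence, if $B$ has generic depth $d$, the closure of
$\rho_d(B)$ is $A'_{N-cd}$ for a cylinder $A'$ of order $k+cd$. We say that $B$ has
\emph{type} $(d,A')$.
\end{para}

The last assertion of the next lemma is the key estimate. It bounds multiplicities by degrees
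with a loss that depends on the order but not on $N$.

\begin{lemma}\label{lem:est}
Let $A$ be a cylinder of order $k$ and put $\delta_N(A)=\deg A_N/\deg X_N$.
The following hold with constants depending only on $F$ and $S$.
\begin{itemize}
\item[\rm(1)] $\deg A_N\asymp\deg A_{N-1}$ and $N^{n+1}|A_N|_\lambda\asymp|A_{N-1}|_\lambda$,
for $N>k$ and $1\le\lambda\le N$.
\item[\rm(2)] $m_N(\lambda+1)\le C\lambda N^{-1}m_N(\lambda)$ for large $N$ and $1\le\lambda\le N/2$.
\item[\rm(3)] $C^{-k-1}\le\delta_N(A)/\deg A_k\le C^{k+1}$, and for $\lambda\ge1$
\[
|A_N|_\lambda\le C^{k+1}(\lambda+k)^{j(A)}\,\delta_N(A)\,m_N(\lambda).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(1) The lower bounds come from projection. For the upper bounds, $A_N$ is a component of
the locus in $A_{N-1}\times\{x_{iN}\}$ cut out by the coefficients of $s^N$ in the equations of $\hF$.

(2) If $x\in X_N$ then $(s+\epsilon)\cdot x\in X_N$, so $s\cdot X_N\subset X_N$.
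Let $B\supset s\cdot X_N$ be a component of $X_N\cap\{x(0)=0\}$, of codimension $q\ge1$.
B\'ezout's inequality gives $|B|_\lambda\le(C\lambda)^qm_N(\lambda)$.
Since $\rho_1(B)$ is dense in $X_{N-c}$, projection and (1) give
$|B|_\lambda\ge C^{-1}N^qm_N(\lambda+1)$.

(3) Choose $n+1$ of the $x_i$ which are \'etale coordinates at the point $x(0)$, for $x$ generic in $A_k$.
Equating their $k$-jets imposes $(n+1)(k+1)$ equations on $A_k\times X_N$, and $A_N$ is a component of the
resulting locus. Hence $\delta_N(A)\le C^{k+1}\deg A_k$ and
$|A_N|_\lambda\le(C(\lambda+k))^{(n+1)(k+1)}|A_k|_\lambda m_N(\lambda)$.
Every set $I_\nu$ for $A_k$ has at least $(n+1)(k+1)-j(A)$ elements, and
$\prod_{l\le k}\frac{\lambda+k}{\lambda+l}\le e^{k+1}$. Therefore
$|A_N|_\lambda\le C^{k+1}(\lambda+k)^{j(A)}(\deg A_k)\,m_N(\lambda)$.

It remains to bound $\delta_N(A)$ from below. If $N\le C(k+1)$ this follows from (1).
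Otherwise cut $A_k$ by general hyperplanes of $S$ and general forms of degree
$\operatorname{lcm}(a_i)$, down to finitely many free $\C^\times$-orbits. For a suitable number of
hyperplanes there are at least $C^{-1}\deg A_k$ orbits. By B\'ezout's inequality it suffices to show that the
closure of the preimage of each orbit has degree at least $C^{-k-1}\deg X_N$.
Scaling $s$, we may specialize the orbit to the constant jets over a point $p\in F$.
Call the corresponding closure $X_N^p$. We claim that
\begin{equation}\label{eq:glue}
s^K\cdot X_N\subset X_N^p\quad\text{for some }K\le C(k+1).
\end{equation}
Granting this, a component of $X_N^p\cap\cJ_N^{\ge K}$ dominates $X_{N-cK}$. The bound then follows from
B\'ezout's inequality, projection and (1).

There are very free curves $g\colon\PP^1\to F$ of bounded degree with $g(0)=p$ and $g(\infty)$
general \cite[IV.3.9]{Kollar}. Precompose $g$ with the $(k+1)$st power map, obtaining a curve of degree
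$d\le C(k+1)$. Attach its point $\infty$ to the point $0$ of a very free curve $u$ with general $N$-jet.
We view the union as a map from the special fibre of the blow-up of $\PP^1_s\times\A^1_\epsilon$ at the origin.
The pull-back of $TF$, twisted by $-(k+1)$ times the strict transform of $\{s=0\}$, has no $H^1$.
So the map deforms, keeping its $k$-jet along that section equal to the constant $p$.

Trivializing the pull-back of $-K_F$ off the exceptional curve gives a lift
$x\in\hF(\C[[\epsilon,s]])$ with $x|_{\epsilon=0}=s^d\cdot\hat u$. Here $\hat u$ is an arbitrary lift of $u$.
In the coordinate $s'=s/\epsilon$ we have $x\equiv(\epsilon^dq(s'))\cdot\hat p$ modulo $s'^{\,k+1}$, with $q$ a unit.
Let $q'$ be monic of degree $k+1$ and inverse to $q$ modulo $s'^{\,k+1}$.
Then $(\epsilon^{k+1}q'(s/\epsilon))\cdot x$ lies in $X_N^p$ and specializes to
$s^{d+k+1}\cdot\hat u$. This proves \eqref{eq:glue}.
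\end{proof}

\section{The boundary of a cylinder}\label{sec:boundary}

\begin{para}
For $d\ge1$ let $\partial_{d,N}A$ be the union of the cylinders $A'$ such that some component of
$A_N\cap\cJ_N^{\ge d}$ has type $(d,A')$. These closed sets have bounded order and decrease with $N$,
so they stabilize to a set $\partial_dA$. For $A'\subset\partial_dA$ we have
$s^d\cdot A'_\infty\subset A_\infty$, where $A_\infty=\varprojlim A_N$.

A jet or arc $x$ over a valuation ring $\cO$ is \emph{$b$-regular} if $s^b$ lies in the ideal generated by
$s^{b+1}$ and the $x_i(s)$. Below, $N'$ and $N''$ denote any integers with
$3N/5\le N'\le2N/3$ and $3N/4\le N''\le4N/5$.
\end{para}

\begin{lemma}\label{lem:newton}
Let $\cO\supset\C$ be a discrete valuation ring. Let $x\in\cJ_N(\cO)$ be $b$-regular, with $x(0)\ne0$ and
with reduction of depth $d$. Suppose that $N$ is large in terms of $b$ and $d$.
\begin{itemize}
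\item[\rm(1)] Up to order $9N/10$, the jet $x$ agrees with a point of $\hF(\cO[[s]])$.
\item[\rm(2)] The jets congruent to $x$ modulo $s^{N'+1}$ form a set $x+\Lambda$, where $\Lambda$ is a direct
summand of rank $(n+1)(N-N')$. This is compatible with extension of $\cO$.
\item[\rm(3)] The residual $N''$-jets of their reductions form an affine-linear space of dimension
$(n+1)(N''-N')+d$ over the residue field.
\end{itemize}
\end{lemma}

\begin{proof}
We use Elkik's lemma \cite[Lemme 1]{Elkik}. Consider a solution over $\cO[[s]]$ modulo $s^{N+1}$ of a polynomial system.
If the ideal of the non-smooth locus, evaluated at it, contains $s^e$ with $2e\le N$,
then it agrees modulo $s^{N+1-e}$ with a true solution.
For $\hF$ that ideal contains a power of $(x_i)$, which gives (1).
Part (2) holds because the equations are linear in the coefficients of index $>N'$.

Let $\cT$ be the kernel of the Jacobian matrix of $\hF$ at the arc in (1). It is reflexive over the
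two-dimensional regular ring $\cO[[s]]$, hence free. Elkik's lemma for the tangent scheme of $\hF$
shows that $\Lambda$ and $s^{N'+1}\cT$ agree up to order $9N/10$.
The arc maps the punctured spectrum of $\cO[[s]]$ to $\hF^\circ$. Hence $\Omega$ takes a unit value on a basis of $\cT$.
Write the reduced arc as $s^d\cdot x'$. Scaling by $s^{-d}$ identifies the reduction $\overline{\cT}$
with a lattice in $x'^*T\hF^\circ[s^{-1}]$. Since $\Omega$ has degree one,
$\det\overline{\cT}=s^{-d}\det x'^*T\hF^\circ$. Thus
$s^{N'+1}\overline{\cT}/s^{N''+1}x'^*T\hF^\circ$ has the dimension stated in (3).
\end{proof}

\begin{proposition}\label{prop:codim}
Let $A'$ be a component of $\partial_dA$.
\begin{itemize}
\item[\rm(1)] We have $d+j(A')\ge j(A)+1$. If equality holds we call $(d,A')$ \emph{principal}.
\item[\rm(2)] Let $(d,A')$ be principal and let $\varphi\in\C(A)^\times$. Let $V_N$ be the set of valuations
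of $\C(A_N)$ whose centre lies in $\cJ_N^{\ge d}$ and maps to the generic point of $A'_{N-cd}$.
There is $b$ such that, for large $N$, each $v\in V_N$ satisfies one of the following: its jet is $b$-regular, or
$(d,A')=(1,A)$ and $v(\varphi)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $d$, for all cylinders at once. Let $v$ be a valuation of $\C(A_\infty)$ centred at the generic
point of $s^d\cdot A'_\infty$, with ring $\cO$ and arc $x$. Let $\varpi\ne0$ be a coefficient of least value among the
$x_{il}$ with $l<a_id$. Let $\bar x$ be the image of $x$ over the $\varpi$-adic completion $\widehat\cO$, which is
a valuation ring. There are three cases.

(a) Suppose $\bar x(0)=0$. Then $\bar x=s^e\cdot x''$ with $0<e<d$, and $x''$ lies generically in a component $A''$ of $\partial_eA$.
Reducing, we get $A'\subset\partial_{d-e}A''$. By induction $d+j(A')\ge j(A)+2$.

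(b) Suppose $\bar x(0)\neq0$ and the $\bar x_i$ have a common topologically nilpotent zero $s_1$ in a finite extension.
Then $\bar x=(s-s_1)\cdot x^\flat$ with $x^\flat$ integral. Since $s_1\neq0$, the arc $x^\flat$ lies in $A_\infty$.
It reduces to the generic point of $s^{d-1}\cdot A'_\infty$. If $d\ge2$, induction gives $d+j(A')\ge j(A)+2$.
If $d=1$ then $A'\subset A$; when $A'=A$, the valuation $v$ is trivial on $\C(A)$.

(c) In the remaining case, Weierstrass preparation shows that $\widehat\cO[[s]]/(\bar x_i)$ is a finite torsion module.
So $\varpi^e\in(x_i)+\varpi^{e+1}\cO[[s]]$ for some $e$, whence $\varpi^e\in(x_i)$.
Some $x_i$ is a unit times $s^{a_id}$ modulo $\varpi$. Hence $x$ is $b$-regular for some $b$.

The valuations of $\C(A_\infty)$ form a compact space in the constructible topology.
The conditions `$b$-regular' and `$v(\varphi)=0$' are open and closed. The preimages of the $V_N$ are closed, and they decrease to
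the set of valuations just considered. This proves (2).

It also reduces (1) to the case where every $v\in V_N$ is $b$-regular for large $N$.
Take a component $B$ of $A_N\cap\cJ_N^{\ge d}$ of type $(d,A')$, and a divisorial valuation with centre $B$.
The reduction of $x+\Lambda$ lies in $B$. By Lemma \ref{lem:newton}, the generic fibre of $B\to A'_{N''}$ has dimension at least
$(n+1)(N-N'')-d$. Since $\dim B<\dim A_N$, this gives (1).
\end{proof}

\begin{remark}\label{rem:uniform}
For fixed $d$, inequality (1) holds for $\partial_{d,N}A$ with $N$ large, uniformly for $A$ in a bounded set.
Indeed, such cylinders are parametrized by a scheme of finite type. The inequality holds on constructible subsets which increase with $N$ and
cover all its complex points, so one of them is the whole scheme.
\end{remark}

\section{Euler's limit formula for the cone}\label{sec:limit}

\begin{para}\label{para:dec}
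Let $B\subset S\times\cJ_N$ have order $k$ and generic depth $d$. Scale the top coordinates to zero one at a time,
in decreasing order of their index in $x'$. The vector fields $s^lE$, $s^l\xi$ with $l\ge1$ are triangular for this order, so they
survive in the limit. We obtain products of coordinate spaces with subvarieties of $S\times\cJ_{N-cd}$ of order $k+cd$.
Repeat this for those which miss the open part, until the total depth exceeds $\epsilon N$ for a small $\epsilon>0$.
This writes $m(B;\lambda)$ as a sum, with repetitions, of \emph{terms of type $(d,A')$}
\begin{equation}\label{eq:term}
\prod_{(i,l)\in I}(a_i\lambda+l)^{-1}\;m(A'_{N-cd};\lambda+d)
\end{equation}
and of \emph{deep terms}. In \eqref{eq:term} we have $d\le\epsilon N$, the cylinder $A'$ has order $k+cd$, and $I$ consists of $O(d)$ coordinates with
$l>N-cd$. A deep term is the multiplicity of a variety on which all $x_{il}$ with $l<\epsilon N$ vanish.

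If $B$ has type $(d,A')$, its \emph{weight} is the number of terms of that same type.
It can be computed on the geometric generic fibre over $A'_{N-cd}$. It is additive, and an affine-linear fibre has weight one.
All other terms have a larger value of $d+j(A')$; for bounded data this follows from Remark \ref{rem:uniform}.

We normalize multiplicities by $M_N(B;\lambda)=N^{\lambda-1}m(B;\lambda)/m_N(1)$ and write $M_N(A;\lambda)$ when $B=A_N$.
Fix $r\ge2$ with $-rK_F$ very ample. For each cylinder choose $f_A\in R_r$ such that $f_A(x(0))$ is non-zero on $A$.
\end{para}

\begin{lemma}\label{lem:limit}
The following hold uniformly for $\lambda$ in compact subsets of $\C\setminus\Z_{\le0}$.
\begin{itemize}
\item[\rm(1)] $M_N(A;\lambda)$ is bounded for large $N$ and $A$ in a bounded set.
\item[\rm(2)] $M_N(A;\lambda)-M_{N-1}(A;\lambda)\to0$.
\item[\rm(3)] For a fixed $f$ as in \eqref{eq:bezout}, let $B$ be the part of $\dv_{A_N}f$ on $\{x(0)=0\}$. Then
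$M_N(B;\lambda)=\sum\omega_{d,A'}M_N(A';\lambda+d)+o(1)$. The sum is over principal pairs, and $\omega_{d,A'}$ is the total weight
of the components of that type. These weights are bounded.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ be as in (3) and put $q=j(A)+1$. Its components are components of $A_N\cap\cJ^{\ge1}_N$, so \S\ref{para:dec} applies.
In \eqref{eq:term} we have $|I|=(n+1)cd+j(A')-q$. So that term contributes
\[
N^{q-d-j(A')}\,\theta\,M_{N-cd}(A';\lambda+d)
\]
to $M_N(B;\lambda)$, where $|\theta|\le C^{d+1}$ by Lemma \ref{lem:est}(1).
The decomposition preserves degrees and $\deg B\le C\deg X_N$. Hence $\sum\delta_{N-cd}(A')\le C^{d+1}$, summed over the terms of depth $d$.
For bounded $d$, these terms are therefore bounded in number and their cylinders form a bounded set.

If $\Re\lambda+d\ge1$, we apply Lemma \ref{lem:est}(2), (3) and the log-convexity of $m_N$.
The terms with given $d$ and $j'=j(A')$ then contribute at most
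\[
C^{d+1}N^q\bigl((d+1)/N\bigr)^{d+j'} .
\]
For small $\epsilon$, the sum of these bounds over $d+j'>q$, $d\le\epsilon N$ is $O(1/N)$.

A deep term involves $O(N)$ weights $a_i\lambda+l$, all with $l\ge\epsilon N$. Its norm is therefore at most a constant times its size
$|\cdot|_{\lambda'}$ at any fixed $\lambda'\ge1$. Since $|B|_{\lambda'}\le Cm_N(\lambda')$, the deep terms contribute $O(N^{\Re\lambda-\lambda'})$.
This is negligible when $\lambda'$ is large.

Now (1) holds for $\Re\lambda\ge1$ by Lemma \ref{lem:est}. By \eqref{eq:bezout} for $f_A(x(0))$, the function
$r\lambda M_N(A;\lambda)$ is $M_N(B;\lambda)$ plus the contribution of cylinders with smaller image in $F$.
All terms of $B$ have $d\ge1$ and $d+j'\ge q$. So (1) extends to the left one strip at a time, by induction on the dimension of the image.

For (2), decompose $A_N$, first scaling the coordinates $x_{iN}$ to zero. The generic fibre over $A_{N-1}$ is affine-linear.
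So one term involves $A_{N-1}$, and all others have $d+j'>j(A)$. The same estimates give
$M_N(A;\lambda)=\theta_NM_{N-1}(A;\lambda)+o(1)$ with $\theta_N=m_{N-1}(1)/N^{n+1}m_N(1)$.
Taking $A=\one$ and $\lambda=1$ shows $\theta_N\to1$. Hence $\theta\to1$ for fixed $d$, which gives (3).
\end{proof}

\begin{para}\label{para:weights}
Let $f$ be $f_A(x(0))$ or a rational function $\varphi$ on $A$ of weight $l$. Let $(d,A')$ be principal and take $b$ as in
Proposition \ref{prop:codim}(2). Consider the divisor of $f$ on the normalization of $A_N$.
Let $\omega_{d,A'}(f)$ be the weight of the push-forward of its $b$-regular components of type $(d,A')$. We compute this number.

Let $\K$ be a finite extension of $\C(A_{N'})$. Consider the $b$-regular divisorial valuations $v$ of $\K$ whose jet
has reduction of depth $d$ and extends to $A_N(\cO_v)$. Let $L_v$ be the affine space in Lemma \ref{lem:newton}(3).
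Its transcendence degree over $\C$ is
\[
\dim A_{N'}-1+(n+1)(N''-N')+d=\dim A'_{N''}.
\]
Let $n_v$ be the degree of $L_v\to A'_{N''}$ if $L_v$ dominates $A'_{N''}$, and $0$ otherwise. We claim that
\begin{equation}\label{eq:omega}
\omega_{d,A'}(f)=[\K:\C(A_{N'})]^{-1}\sum_vv(f)\,n_v .
\end{equation}

To see this, pass to the normalization of $A_N$ in $\K\cdot\C(A_N)$. A $b$-regular divisor of type $(d,A')$ restricts to
some $v$ as above, because the extension problem is linear. The affine space $x+\Lambda$ over $\cO_v$ maps birationally to this normalization,
and the divisor has a centre on it. So the divisor is the special fibre of $x+\Lambda$.
Conversely, if $n_v\ne0$, this special fibre is generically finite over its image in $A_N$, so it is such a divisor.
Its geometric generic fibre over $A'_{N-cd}$ consists of $n_v$ affine-linear spaces. This proves \eqref{eq:omega}.

By Lemma \ref{lem:newton}(1), the right-hand side depends only on $N'$ and $N''$. We may use the same $N'$, $N''$ for $N$ and $N+1$.
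Hence $\omega_{d,A'}(f)$ is independent of large $N$. We define the formal sum of cylinders
\[
\Dv f=\dv_Af+\sum\omega_{d,A'}(f)\,t^dA',
\]
where for $f=f_A$ the pair $(1,A)$ is omitted. The coefficients of $\Dv f_A$ are non-negative.
Functions of cylinders are extended $\R[t]$-linearly. We write $[A]\in CH^*(S\times F)[z]$ for the equivariant class of $A$ and
\[
P_A=\pr_{S*}\bigl(\hGamma_F\,t^{-c_1}[A]\bigr)\big|_{z=1}\in H^*(S)[\log t].
\]
\end{para}

\begin{proposition}\label{prop:Z}
There are constants $w_A\ge0$ and series $\cZ_A(t)=\sum_dt^d\cZ_{A,d}$ with $\cZ_{A,d}\in H^*(S)[\log t]$ and $\cZ_{A,0}=P_A$,
convergent for all $t>0$, such that
\begin{equation}\label{eq:rel}
l\,\cZ_A=\cZ_{\Dv\varphi},\qquad -r\,t\partial_t\cZ_A=\cZ_{\Dv f_A}+w_A\,t\,\cZ_A .
\end{equation}
If a linear form $\eta$ on $H^*(S)$ is non-negative on effective classes, then $\eta\cZ_A(t)\ge0$.
Up to one positive constant, the Mellin transform $M(A;\lambda)=\int_0^\infty\cZ_A\,t^{\lambda-1}dt$ is a limit of the $M_N(A;\lambda)$.
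\end{proposition}

\begin{proof}
Let $M$ and $\delta$ be the limits of $M_N$ and $\delta_N$ along a fixed non-principal ultrafilter. Write $\varphi$ as a ratio of two sections.
Then \eqref{eq:bezout}, Lemma \ref{lem:limit} and Proposition \ref{prop:codim}(2) give the Mellin transform of \eqref{eq:rel}.
Here $w_A$ is the limit of the total weight of type $(1,A)$.

The polar part of $m(A_N;\lambda)$ at $\lambda=0$ is computed by localization on the open part, along the constant jets.
Their normal bundle is $\bigoplus_{l=1}^NT\hF^\circ$, with weight $l$ on the $l$th summand. So the polar part is
\[
\pr_{S*}\frac{[A]}{(\lambda-c_1)\;N!^{\,n+1}\prod_{l=1}^N\prod_i(1+\gamma_i/l)},
\]
where $\gamma_i$ are the Chern roots of $F$. By Euler's formula, the polar part of $M(A;\lambda)$ is
$\kappa\pr_{S*}(\hGamma_F[A]/(\lambda-c_1))$ for a constant $\kappa\ge0$.

Let $\cZ_A$ be the inverse Mellin transform of $M(A;\lambda)$. Each $\eta M_N$ is the Mellin transform of a positive measure, so $\eta\cZ_A\ge0$.
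We show that $\cZ_A$ is the sum of its residues. Apply the second relation repeatedly until every term has total shift $d\ge K$.
This writes $M(A;\lambda)$ as a sum of terms
\[
w\prod_{p=1}^{q}(\lambda+k_p)^{-1}M(A';\lambda+d),\qquad w\ge0,\quad 0\le k_p<K .
\]
Each value of $k_p$ occurs at most $n+1$ times, and $d+j(A')=j(A)+q$. Hence $q$, $d$ and the order of $A'$ are $O(K)$.
Taking degrees at each step and using Lemma \ref{lem:est}(1) gives $\sum w\,\delta(A')\le C^K$.

On the line $\Re\lambda=3/2-K$, the product is at most $C^KK^{-q}(1+|\lambda|)^{-2}$. By Lemma \ref{lem:est}(2), (3) we have
$\|M(A';\lambda+d)\|\le C^K\delta(A')K^{j(A')+d-K}$ there. So the integral over this line is $O((Ct/K)^K)$, which tends to zero.

The second relation determines all $\cZ_{A,d}$ from the $\cZ_{A,0}=\kappa P_A$, by induction on $d$ and on the dimension of the image of $A$ in $F$.
Since $M(\one;1)=1$, we have $\kappa>0$. We divide by $\kappa$.
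\end{proof}

\section{Comparison with Gromov--Witten theory}\label{sec:GW}

We now build a second solution of \eqref{eq:rel} from stable maps. Chow groups are rational and equivariant for the
scaling of $s$, with $z=c_1(T_0^*\PP^1)$. The factor $S$ is often suppressed.
Each argument in this section involves finitely many cylinders, functions and values of $d$.
We take $N$, and then $D$, large enough for these.

\begin{para}
Embed $F$ in $P=\PP(V)$, $V=R_r^*$, with normal bundle $\cN$. Let $g=1+g_1s+\dots+g_Ns^N$ with $g_l\in\operatorname{End}V$.
Let $\mathcal{P}_g$ be the affine blow-up (dilatation) of $P\times\PP^1$ along the subscheme $g^{-1}F$ of the divisor $\{s^{N+1}=0\}$.
It is smooth over $\PP^1$. Its sections are the maps $u\colon\PP^1\to P$ for which the $N$-jet of $gu$ lies in $F$.
Its fibre over $0$ is the total space of $\cN$, with weight $(N+1)z$.

Let $\cD_D$ be the stack of pairs consisting of $g$ and a one-pointed genus zero stable map to $\mathcal{P}_g$.
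The map has degree one over $\PP^1$ and degree $rD$ in $P$, and its marked point lies over $0$.
Let $\cD_D^\circ$ be the open part with no bubble over $0$. The $g$ act transitively on the $N$-jets at a point of $P$.
Hence $\cD_D^\circ$ is smooth of the virtual dimension, and the jet of $gu$ defines a smooth map $\cD_D^\circ\to F_N$ with irreducible fibres.
Let $\overline A_D\subset S\times\cD_D$ be the closure of the preimage of $A$.

The complement of $\cD_D^\circ$ is covered by the finite gluing maps from
$\Mbar_{0,2}(\cN,e)\times_\cN\cD_{D-e}$, $e\ge1$. As $\cN$ is globally generated, this stack is a torsor over
$\Mbar_{0,2}(F,e)\times_F\cD_{D-e}$ under a vector bundle $\cB_e$. Its fibre is the space of sections of $\cN$ on the bubble
which vanish at the attaching point. Its rank is $re\dim V-e$, whereas $\dim\cD^\circ_D-\dim\cD^\circ_{D-e}=re\dim V$.

Let $B$ be an invariant prime cycle whose generic bubble over $0$ has degree $e$. Lift it to the torsor, write its class as a pull-back, and push forward to $\cD_{D-e}$.
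We get a class $\res B$. It is supported on the closure of the set of sections obtained by removing the bubble. Measuring codimension from the virtual dimension,
\begin{equation}\label{eq:res}
\operatorname{codim}\res B=\operatorname{codim}B-e .
\end{equation}
\end{para}

\begin{para}
The fixed loci of $\cD_D$ are $\Mbar_{0,2}(F,d)\times_FE_{D-d}$ for $0\le d\le D$, the first factor being absent for $d=0$.
Here $E_D=\Mbar_{0,1}(P,rD)\times_PF$ parametrizes the bubbles over $\infty$, and $E_0=F$.
After inverting $z$, any class $\gamma$ is a sum of push-forwards of classes $\gamma_d$ from these loci \cite{Kresch}.
Push $e(\cB_d)\cap\gamma_d$ forward to $E_{D-d}$ and multiply by the Euler class of the normal bundle of $E_{D-d}$ in $\cD^\circ_{D-d}$.
Call the result $I_d(\gamma)$. It has the following properties.
\begin{itemize}
\item[(a)] $I_0(\gamma)=\gamma|_{E_D}$. In particular $I_0(\overline A_D)=[A]$.
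\item[(b)] $I_d(B)=I_{d-e}(\res B)$. Indeed, localization on the torsor divides by $e(\cB_e)$, and gluing gives $e(\cB_d)=e(\cB_e)e(\cB_{d-e})$.
\item[(c)] $I_d(\operatorname{ev}^*\alpha\cap[\cD_D]^{\rm vir})=\JJ_d(-z)\alpha$, by virtual localization \cite{GP}. The virtual normal bundle
consists of $\cB_d$, the smoothing of the node, of weight $-z-\psi$, and the normal bundle of $E_{D-d}$.
\item[(d)] Let $\cO(1)$ be pulled back by Givental's morphism $\cD_D\to\PP(V[s]_{\le rD})$ \cite{Giv96}. Linearize it so that $f_A(u(0))$ is an invariant section.
Then $I_d(c_1(\cO(1))\cap\gamma)=r(c_1-dz)I_d(\gamma)$.
\end{itemize}
The class $[\cD_D]^{\rm vir}-[\overline\one_D]$ comes from the boundary. By \eqref{eq:res} it is killed by $I_d$. Hence
\begin{equation}\label{eq:J}
I_d(\overline\one_D)=\JJ_d(-z)1 .
\end{equation}
We put $I_d^D(t^eA)=I_{d-e}(\overline A_{D-e})$.
\end{para}

\begin{lemma}\label{lem:rel}
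There are rational numbers $w_{A,D}$, which may depend on $N$, such that
\[
lz\,I^D_d(A)=I^D_d(\Dv\varphi),\qquad
r(c_1-dz)\,I^D_d(A)=I^D_d(\Dv f_A+w_{A,D}\,tA).
\]
\end{lemma}

\begin{proof}
Apply $I_d$ to the divisor of $f=\varphi$ or $f_A(u(0))$ on $\overline A_D$. We must compute $\res B$ for its boundary components $B$.
We pass to the $\C^\times$-bundle on which $u\in V[s]$ is an actual polynomial. We then pass to the $r$-fold cover on which the jet of $gu$ is lifted to a jet $x$ in $\hF^\circ$.
Call the result $\widehat A_D$. Its function field is generated over $\C(A_N)$ by $g$ and the higher coefficients of $\tilde x=gu\bmod s^{rD+1}$.
The same is done for $A'$, so the factors $r$ cancel.

\emph{Step 1: $x$ is integral.} Consider a point of $\widehat A_D$ over a complete discrete valuation ring $\cO$, which we may extend.
Suppose it has no bubbles generically and a bubble of degree $e$ over $0$ in the special fibre. Let $C\to\Spec\cO[[s]]$ be its domain near $s=0$.
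The pull-back of $\cO_P(1)$ is $\cO_C(-r\beta)$ for an effective exceptional Cartier divisor $\beta$, since its degrees on the bubble are divisible by $r$.

The map $gu$ sends $C_N=\{s^{N+1}=0\}$ to $F$. We have $H^0(\cO_{C_N})=\cO[s]/s^{N+1}$ and $H^1(\cO_{C_N})=0$.
So line bundles on $C_N$ are determined by their degrees, and the pull-back of $-K_F$ is $\cO_C(-\beta)|_{C_N}$.
The sections $x_i$ thus become functions on $C_N$. This shows that $x\in A_N(\cO)$. Its reduction has depth $e$, and its residual lifts the jet of the section obtained by removing the bubble.

By \eqref{eq:res} and Proposition \ref{prop:codim}(1), $\res B$ is therefore zero unless $B$ dominates $\overline{A'}_{D-e}$ for a principal pair $(e,A')$.
In that case $\res B$ is a multiple of $[\overline{A'}_{D-e}]$.
For $f_A$ we define $w_{A,D}$ as the total contribution of $(1,A)$. In all other cases only $b$-regular divisors contribute, by
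Proposition \ref{prop:codim}(2). We show that they contribute \eqref{eq:omega}.

\emph{Step 2: regular divisors.} Only finitely many valuations of $\C(A_{N'})$ arise from these divisors or from those in \S\ref{para:weights}.
Choose $\K$ so that, for all $v$ above them, the $N'$-jet has a stable model $C$ over $\cO_v[[s]]$.
By regularity, $C$ and its bubble in $F$ are the same for all $\tilde x$ extending this jet.

The map lifts to $\mathcal{P}_g$ exactly when, for all equations $q$ of $F\subset P$,
\[
q(\tilde x)\in s^{N+1}\cO_C(-r\beta\deg q).
\]
The quotient by $s^{N+1}$ gives the section of $\cN$ on the bubble. Since $2N'\ge6N/5$, this condition is affine-linear in the coefficients of $\tilde x$ of index $>N'$.
It has a solution by Lemma \ref{lem:newton}(1). So the integral pairs $(\tilde x,g)$ form an affine space over $\cO_v$.
As in \S\ref{para:weights}, the only possible contributing divisor over $v$ is its special fibre $R_v$. It can contribute only if $n_v\ne0$.

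Suppose $n_v\neq0$. Removing the bubble, and recording the section of $\cN$ on it, maps $R_v$ to the $\cB_e$-torsor over
$L_v\times_{A'_{N''}}\widehat{A'}_{D-e}$. This map is injective. Indeed, suppose that a variation $\xi$ of $\tilde x$ reduces to zero and that $dq(\xi)/s^{N+1}$ vanishes on the bubble.
Then $dq(\xi)/s^{N+1}$ vanishes on the whole reduced special fibre of $C$. So $\xi$ is divisible by the uniformizer within the lattice of solutions.

Source and target have the same dimension, since $e+j(A')=j(A)+1$. So the map is birational.
Hence $R_v$ is a divisor, $f$ has order $v(f)$ along it, and its class $\res$ is $n_v[\widehat{A'}_{D-e}]$.
Summing over $v$ gives \eqref{eq:omega}.
\end{proof}

The second relation determines $I_d^D(A)$ recursively from $I_0$. So $I^D_d(A)$ is pulled back from $S\times F$, and we regard it as a class there.

\begin{proposition}\label{prop:compare}
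The class $I_d(A)=I^D_d(A)$ is independent of large $N$ and $D$. There is $w\in\R$ such that $\cZ_A=e^{-wt}\cY_A$ for all cylinders $A$, where
\[
\cY_A=\sum_dt^d\cY_{A,d},\qquad\cY_{A,d}=\pr_{S*}\bigl(\hGamma_F\,t^{-c_1}I_d(A)\bigr)\big|_{z=1}.
\]
\end{proposition}

\begin{proof}
Put $\Delta_A=\cZ_{A,1}-\cY_{A,1}$ and $\varepsilon_A=w_A-w_{A,D}$. Comparing \eqref{eq:rel} with Lemma \ref{lem:rel} gives
\begin{equation}\label{eq:Delta}
l\Delta_A=\Delta_{\dv\varphi},\qquad -r(t\partial_t+1)\Delta_A-\Delta_{\dv f_A}=\varepsilon_AP_A .
\end{equation}
The relations $lz[A]=[\dv\varphi]$ present the equivariant Chow group \cite[Theorem 2.1]{Brion}.
So $\Delta_A$, and hence $\varepsilon_AP_A$, depends linearly on $[A]|_{z=1}\in CH^*(S\times F)$.

We deduce that $\varepsilon_A$ is constant. Filter $H^*(S)[\log t]$ by the complex dimension of the homology class plus the power of $\log t$.
Then $P_A$ is non-zero, and its filtration degree is the dimension of the image of $A$ in $S\times F$.
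Let $Y'\subset Y$ be subvarieties of $S\times F$, with $Y'$ a divisor at whose generic point $Y$ is smooth.
Put $\chi(A)=(\varepsilon_A-\varepsilon_Y)P_A$, a linear function of $[A]$.

Let $H$ be ample on $S\times F$ and let $a$ be large. A general section of $\Omega^1_F(aH)|_Y$ vanishing on $Y'$ is a function on $TF|_Y$.
Since $n\ge2$, its divisor is $Y'+A$, with $A$ irreducible and dominating $Y$. Thus $[A]=z[Y]+aH[Y]-[Y']$ and
\[
(\varepsilon_A-\varepsilon_Y)P_A=\chi(aH[Y]-[Y']).
\]
The right-hand side has filtration degree less than $\dim Y$, so both sides vanish. Varying $a$ gives $\varepsilon_{Y'}=\varepsilon_Y$.
Hence $\varepsilon$ is constant on subvarieties of $S\times F$. By linearity it is constant on all cylinders, say $\varepsilon_A=rw$.

Now \eqref{eq:Delta} gives $\Delta_A=-wP_A$. By \eqref{eq:J}, $\Delta_\one$ does not depend on $N$ or $D$, and so neither does $w$.
Hence $w_{A,D}=w_A-rw$, which proves the first assertion. Both $\cZ_A$ and $e^{-wt}\cY_A$ satisfy the second relation in \eqref{eq:rel}
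with leading term $P_A$, so they agree.
\end{proof}

\begin{lemma}\label{lem:span}
For $\alpha\in CH^j(S\times F)$, the series $\sum_d\pr_{S*}(\hGamma_F\,t^{d-c_1}\JJ_d(-1)\alpha)$ is a linear combination of
series $t^e\cY_A$ with $e\ge0$ and $e+j(A)\le j$.
\end{lemma}

\begin{proof}
Since $I_0(A)=[A]$, we can choose successively cycles $\alpha_e$ on $S\times F$, with coefficients in $\mathbb{Q}[z^{\pm1}]$ and of total degree $j-e$, such that
$\JJ_d(-z)\alpha=\sum_eI_{d-e}(\alpha_e)$ for all $d$. We show by induction that the class of $\alpha_e$ is polynomial in $z$.
We then choose $\alpha_e$ itself polynomial, and zero for $e>j$.

Suppose that
\[
\JJ_d(-z)\alpha-\sum_{i<e}I_{d-i}(\alpha_i)=\sum_{i\ge e}I_{d-i}(\gamma^i)
\]
with non-localized classes $\gamma^i$ on $\cD_{D-i}$. For $e=0$ this is property (c). Taking $d=e$ gives
$\alpha_e=\gamma^e|_{E_{D-e}}$, which is polynomial.

The torus contracts the smooth stack $\cD^\circ_{D-e}$ onto $E_{D-e}$, so it is an affine space fibration over $E_{D-e}$ \cite[\S5]{AHR}.
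Hence $\gamma^e-\overline{(\alpha_e)}_{D-e}$ vanishes on $\cD^\circ_{D-e}$ and comes from the boundary. By property (b), the displayed identity holds for $e+1$.
\end{proof}

\section{Positivity and a proof of Theorem \ref{thm:decay}}\label{sec:pos}

In the two lemmas below $S$ is a point, and $M(\lambda)=M(\one;\lambda)$. By \eqref{eq:J} this is the Mellin transform of $e^{-wt}Z_1(t)$;
in particular $w$ does not depend on $S$. We use the standard fact that all non-constant rational curves through a very general point $p\in F$ are free
\cite[II.3.11]{Kollar}. So the maps $u\colon\PP^1\to F$ of degree $d$ with $u(\infty)=p$ form a smooth scheme of dimension $d$.

\begin{lemma}\label{lem:G}
We have $G_d\ge0$ for all $d$.
\end{lemma}

\begin{proof}
Consider stable maps to $F\times\PP^1$ of degree $(d,1)$, with value $p$ and no bubble over $\infty$.
By localization, the equivariant integral of their virtual class is $G_d$ when $c_1(T_0\PP^1)=1$.
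This stack maps properly to the affine space of polynomials $\hat p\,s^{rd}+\cdots$ in $V[s]$, whose weights are then positive.

The locus with $k\ge1$ bubbles of total degree $e$ has image of dimension at most $d-e+k\le d$. The dimension is in fact less than $d$.
For if $k=e$, then all bubbles have degree one. Such curves lie in a closed subset missing $p$, so their attaching points cannot move freely.
Thus the virtual class pushes forward to the closure of the locus without bubbles. Its multiplicity is non-negative.
\end{proof}

\begin{lemma}\label{lem:growth}
Write $e^{wt}G(t)=\sum_KG'_Kt^K$. Then $|G'_K|\,M(K+1)\le M(1)$.
\end{lemma}

\begin{proof}
The coefficient of $(\log t)^n$ in $e^{-wt}Z_1(t)$ is a constant times $e^{-wt}G(-t)$.
So $\pm G'_K$ is the ratio of the coefficients of the poles of order $n+1$ of $M$ at $-K$ and at $0$.

Call $x_{il}$ \emph{low} if $l<a_iK$. Degenerate $X_N$ by multiplying each low coordinate by $\epsilon^{l-a_iK}$ and letting $\epsilon\to0$.
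In the limit the other coordinates define a point of $\cJ_N^{\ge K}$. Moreover the polynomial $(\sum_{l\le a_iK}x_{il}s^l)$ lies in $\hF$.
The fields $s^lE$ $(l\ge1)$ and $s^l\xi$ $(l>cK)$ survive, and act only on the non-low coordinates.
Next scale the top coordinates to zero. We get coordinate spaces times varieties $Y\subset\{\text{low}\}\times\cJ_{N-cK}$.
Finally cut $Y$ by the low coordinates in increasing order of $l/a_i$, using \eqref{eq:bezout}.
We end with boundedly many subvarieties of $\cJ_{N-cK}$. Those which meet the open part come from a bounded set of cylinders.
Only those which dominate $F$ have a pole of order $n+1$ at $\lambda=-K$.

A polynomial in $\hF$ of degree $K$ with given very general leading coefficient is a monic scalar polynomial times a based map.
Such polynomials form a space of dimension $K$, and those of depth at least $d$ form a space of dimension $K-d$.
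Hence a dominant $Y$ has dimension $K+\dim X_{N-cK}-i$ with $i\ge0$. It comes with $i$ extra top coordinates, so it contributes $O(N^{-i})$ to the pole.

If $i=0$, then $Y$ is pulled back from a component of the family of these polynomials. A dominant chain of cuts has exactly $K$ steps and ends at $X_{N-cK}$.
By the same dimension count, the $p$th coordinate used has $\sigma_p:=l/a_i\le p-1$.
In the limit these chains contribute
\[
Q(\lambda)M(\lambda+K),\qquad Q(\lambda)=\sum_\sigma q_\sigma\prod_{p=1}^K(\lambda+\sigma_p)^{-1},\quad q_\sigma\ge0 .
\]
Therefore $|G'_K|=|Q(-K)|\le\sum_\sigma q_\sigma/K!\le Q(1)$. All other contributions are positive at $\lambda=1$, so $Q(1)M(K+1)\le M(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Take $S=F$ and apply Lemma \ref{lem:span} to the diagonal. Pairing with $\beta$, we see that $Z_\beta$ is a linear combination of components of
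$t^e\cY_A$ with $e+j(A)\le n$. The norm of an effective class is bounded by a constant times its degree.
So every linear form on $H^*(S)$ is a combination of forms $\eta$ as in Proposition \ref{prop:Z}.
It suffices to show that
\[
\eta\cZ_A(t)=t^j\int_{[T+w,\infty)}e^{-ut}d\nu(u),\qquad j=j(A),\quad\nu\ge0 .
\]

We claim that $\prod_{p<q}(-t\partial_t+j+p)\,\cZ_A$ is a non-negative combination of series $t^d\cZ_{A'}$ with $d+j(A')\le j+q$.
This follows by induction on $q$ from \eqref{eq:rel} and
\[
(-t\partial_t+j+q)\,t^d\cZ_{A'}=t^d(-t\partial_t\cZ_{A'})+(j+q-d)\,t^d\cZ_{A'} .
\]
The operator in the claim equals $t^{j+q}(-\partial_t)^qt^{-j}$. So $t^{-j}\eta\cZ_A$ is completely monotone.
By Bernstein's theorem it is the Laplace transform of a positive measure $\nu$ on $[0,\infty)$.

By Lemma \ref{lem:est}(3) and Lemma \ref{lem:growth},
\[
(K+j)!\int u^{-K-1-j}d\nu(u)=\eta M(A;K+1)\le CK^jM(K+1)\le CK^j/|G'_K| .
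\]
By Lemma \ref{lem:G}, the function $G$ attains its exponential type $T$ on the positive axis. Hence $\limsup(K!\,|G'_K|)^{1/K}\ge T+w$.
It follows that $\nu$ has no mass below $T+w$.
\end{proof}

\section{Laurent polynomial mirrors and a proof of Theorem \ref{thm:mirror}}\label{sec:mirror}

\begin{para}\label{para:ODE}
Put $t=1/z$. We recall two standard facts about the irregular singularity; see \cite[\S12]{Wasow} and \cite{BJL,GGI}.
\begin{itemize}
\item[(a)] On a closed sector of opening less than $\pi$, a gauge transformation with bounded inverse splits the quantum connection into blocks
indexed by the eigenvalues $u$ of $c_1\star$. A non-zero solution in the block $u$ has norm $\exp(-\Re(ut)+o(|t|))$.
\item[(b)] A simple eigenvalue $T$ has a formal solution $e^{-Tt}(\Psi+\Psi_1t^{-1}+\cdots)$ with $(\Psi,\Psi)=1$, unique up to sign.
If no eigenvalue lies on $(T,\infty)$, its Borel sum in the positive direction is a flat section with this expansion on a sector $|\arg t|<\pi/2+\epsilon'$.
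\end{itemize}
The unitarity of $L(z)$ gives $(\mathfrak{s}_\alpha(e^{-\pi\iu}z),\mathfrak{s}(z))=(e^{\pi\iu\mu}e^{-\pi\iu c_1}\alpha,\hGamma_F)$.
This equals $(2\pi)^n\chi(\cO_F)=(2\pi)^n$ for $\alpha=\hGamma_F$, and $\iu^n$ for the point class.
\end{para}

\begin{proof}[Proof of Theorem \ref{thm:mirror}]
Fix a splitting on $|\arg t|\le\pi/2-\epsilon$. Take $\epsilon$ so small that, for every eigenvalue $u\ne T$, this sector contains a ray on which $\Re((u-T)t)<0$.
This is possible because no eigenvalue lies on $(T,\infty)$.
By Theorem \ref{thm:decay}, $\mathfrak{s}$ lies in the one-dimensional block $T$. So does the Borel sum in \S\ref{para:ODE}(b).
Computing the self-pairing, we find that $\mathfrak{s}$ is $(2\pi)^{n/2}$ times that Borel sum, for a suitable sign of $\Psi$.
Thus $Z_1(t)$ is the Borel sum of
\begin{equation}\label{eq:series}
(2\pi/t)^{n/2}e^{-Tt}\sum_{k\ge0}a_k(-t)^{-k},\qquad a_k=(-1)^k(1,\Psi_k),\quad\Psi_0=\Psi .
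\end{equation}

We have $G(t)=\iu^{-n}t^{-n/2}(1,\mathfrak{s}_{\rm pt}(e^{-\pi\iu}z))$. Decompose this flat section by the dual splitting, so that
$G=\sum_ug_u$ with $|g_u(t)|\le\exp(\Re(ut)+o(|t|))$. The pairing with $\mathfrak{s}$ determines the component in the block $T$:
\[
g_T(t)\sim(2\pi t)^{-n/2}e^{Tt}\sum_ka_kt^{-k}.
\]

Let $y_*$ be the minimum point of $W$ on $(\R_{>0})^n$. We write $G(t)$ as the average of $e^{tW}$ over the torus $|y|=y_*$.
Since the exponents generate $\Z^n$, the function $\Re W$ on this torus attains its maximum only at $y_*$.
Laplace's method gives $W(y_*)=T$ and
\[
G(t)\sim(2\pi t)^{-n/2}e^{Tt}\sum_kb_kt^{-k},\qquad
\int_{(\R_{>0})^n}e^{-tW}\frac{dy}{y}\sim(2\pi/t)^{n/2}e^{-Tt}\sum_kb_k(-t)^{-k},
\]
with the same $b_k$ in both expansions.

For $u\ne T$, rotating the ray of integration continues $\int_1^\infty g_u(t)e^{-\zeta t}dt$ holomorphically to a neighbourhood of $[T,\infty)$.
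So the Laplace transform of $G-g_T$ is holomorphic at $\zeta=T$. This forces $a_k=b_k$ for all $k$, since otherwise a high derivative would be unbounded as $\zeta\downarrow T$.

Finally, the volume of $\{W\le u\}\subset(\R_{>0})^n$ is real-analytic for $u>T$ and has a convergent Puiseux expansion at $T$.
This is because $y_*$ is the only critical point of $W$ there and is non-degenerate.
Hence the integral of $e^{-tW}$ is the Borel sum of \eqref{eq:series} as well, and equals $Z_1(t)$.
\end{proof}

\end{document}
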